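\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\noindent{\it Proof of the Claim: }}{\hspace*{\fill}$\diamond$\par\smallskip}
\newcommand{\lin}{\mathrm{OPT}_{\mathrm{LP}}}

\title{The Salesmen's Separate Tours:\\ A $3/2$ Bound on the Integrality Gap and Approximation Ratio for Steiner Multicycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a deterministic polynomial-time $3/2$-approximation algorithm for the metric Steiner multicycle problem. This problem asks for disjoint cycles of minimum total cost such that each of several given groups of cities lies on a single cycle. The best published ratio was $3$, and a ratio of $2$ can be derived from the primal-dual algorithm for Steiner forests. Our bound is relative to the cut LP and holds for every $0$--$1$ proper function. With a single group it is the bound of Christofides and Wolsey for the TSP.

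Our approach resembles an idea of Seb\H{o} and van Zuylen for the $s-t$ path TSP: discard the edges of the narrow cuts, and then reconnect without disturbing parity. Here the reconnection consists of detours through parts that have already been built. Every narrow cut is crossed an even number of times, and a splitting-off argument shows that the LP value on the discarded edges pays for the detours.

Two older bounds improve as a consequence. For joining given pairs of nodes by $k\ge2$ edge-disjoint paths, with multiple copies of edges allowed, the ratio drops from $2$ to $3/2$ for even $k$ and to $3/2+1/(2k)$ for odd $k$. For partitioning a metric space into cycles, paths or trees of exactly $k$ nodes, it drops from about $4(1-1/k)$ to $3(1-1/k)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of the (metric) \emph{Steiner multicycle problem} consists of a set $V$ of $n$ cities, costs $c:\binom V2\to\mathbb{Q}_{\ge0}$ satisfying the triangle inequality, and pairwise disjoint subsets of $V$ called \emph{groups}. A \emph{multicycle} is a collection of cycles whose node sets partition $V$. A single node counts as a cycle of cost $0$, and two copies of an edge form a cycle on two nodes. The task is to find a cheapest multicycle in which every group lies on one cycle. Groups may share a cycle, and the algorithm has to decide which of them do. The problem is thus related to the Traveling Salesman Problem (TSP) as Steiner forests are to spanning trees.

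If $V$ is the only group, we have the TSP itself. The algorithm of Christofides~\cite{Chr} and Serdyukov~\cite{Ser} takes a cheapest spanning tree and adds a \emph{parity correction}, a cheapest edge set that makes all degrees even. Wolsey~\cite{Wol} compared both parts with a linear program. For arbitrary groups the corresponding program is the \emph{cut LP}
\begin{equation}\label{eq:lp}
\begin{array}{lll}
\text{Min} & c(x):=\sum_{e}c(e)x(e)\\[2pt]
\text{subject to:} & \sum_{e\in\delta(U)}x(e)\ge 2f(U) & \text{for all } U\subseteq V,\\[2pt]
& x(e)\ge0 & \text{for all } e\in\binom V2 .
\end{array}
\end{equation}
Here $\delta(U)$ is the set of edges with exactly one end in $U$. We put $f(U)=1$ if $U$ \emph{splits} a group, that is, contains some but not all of its nodes, and $f(U)=0$ otherwise. Write $\lin$ for the optimum value. In the case of the TSP, the tree costs at most $\lin$ and the parity correction at most $\lin/2$. So the \emph{integrality gap}, the worst ratio of the cost of an optimal solution to $\lin$, is then at most $3/2$. Karlin, Klein and Oveis Gharan~\cite{KKO1,KKO2} lowered the ratio and the gap for the TSP by $10^{-36}$, and Gurvits, Klein and Leake~\cite{GKL} by $10^{-34}$.

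\medskip
The problem with many groups was introduced by Pereira, San Felice, Hokama and Xavier~\cite{PSHX} as a model of collaborative freight transport, together with a $4$-approximation algorithm. Lintzmayer, Miyazawa, Moura and Xavier~\cite{LMMX} found a randomized approximation scheme for the Euclidean plane. For general metrics, Fernandes, Lintzmayer and Moura~\cite{FLM} reached the ratio $3$ by adding a parity correction to the output of Jain's network design algorithm~\cite{Jain}. Whether Christofides' ratio can be attained remained open.

The fair benchmark is in fact $2$. The primal-dual Steiner forest~\cite{AKR,GW} costs at most twice the optimum of (\ref{eq:lp}) with right-hand side $f(U)$, hence at most $\lin$, and it can be doubled and shortcut. This works for all \emph{proper} functions in the sense of Goemans and Williamson~\cite{GW}. These are the functions $f:2^V\to\{0,1\}$ with
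\[
f(V)=0,\qquad f(U)=f(V\setminus U),\qquad f(A\cup B)\le\max\{f(A),f(B)\}\ \text{ for disjoint }A,B .
\]
We work in this generality, with $f$ given by an oracle, and look for an \emph{$f$-multicycle}: a multicycle with $f(W)=0$ for the node set $W$ of each of its cycles. A set $U$ with $f(U)=1$ is not a union of such sets $W$, so some cycle crosses $\delta(U)$ at least twice. Hence (\ref{eq:lp}) is a relaxation.

A bound below $2$ cannot be taken for granted once solutions may be disconnected. In the multiple-depot TSP, where every cycle must contain a depot, the analogous LP has integrality gap $2$~\cite{DKM}. The recent ratio $1+1/\sqrt2$ of Zhao, Liu and Xiao~\cite{ZLX} for that problem is measured against the integer optimum.

\medskip
The obstacle to Wolsey's argument is familiar from the $s-t$ path TSP. Half of an LP solution $x$ bounds the parity correction only if no correction is needed across the \emph{narrow} cuts, those of $x$-value less than $2$ (An, Kleinberg and Shmoys~\cite{AKS}). Gao~\cite{Gao} dealt with graph metrics by choosing a tree that has the right parity in all narrow cuts. For general metrics, Seb\H{o} and van Zuylen~\cite{SvZ} gave up the spanning tree. They delete the edges of a family of narrow cuts, take a cheapest forest in the rest, and correct its parity. Any connectivity still missing is restored by doubled edges, which are harmless for parity, and the savings from the deletion pay for them. Traub~\cite{Traub} carried this method over to $T$-tours.

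\medskip
In this paper we find an $f$-multicycle of cost at most $\frac32\lin$. In our setting a narrow cut may have value close to $0$, so $x$ may offer almost nothing towards repairing its parity. On the other hand, no narrow cut has to be crossed. We therefore set aside the edges of all narrow cuts, and only ask that each of the remaining pieces, which we call blocks, become connected. The part of $x$ inside a block may be too weak to pay for a spanning tree of it. In that case we reconnect the block by \emph{detours} through blocks treated earlier. A detour returns to the block in which it started, so it crosses every narrow cut an even number of times, just as a doubled edge does.

Treating connected sets as free is a standard device in greedy algorithms for Steiner forests, see Gupta and Kumar~\cite{GK}. What we show is that, if the sets and their order are read off from the narrow cuts, then trees and detours together cost at most $\lin$. The proof uses splitting off, in the way Goemans and Bertsimas~\cite{GB} used it to remove Steiner nodes. The algorithm itself needs only an LP solution, a Gomory--Hu tree, shortest paths, minimum spanning trees and one parity correction. Consequences for survivable network design and for the exact partitioning problems of~\cite{GW} are derived at the end of Section~\ref{sec:analysis}.

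\section{Preliminaries}\label{sec:prelim}

This section fixes notation, states the two classical results behind the analysis, and describes the structure of the narrow cuts.

\medskip
For a vector $y$ indexed by edges and an edge set $A$, let $y(A):=\sum_{e\in A}y(e)$. For a length function $d$, let $d(y):=\sum_e d(e)y(e)$. The restriction of $y$ to the edges with both ends in $K$ is denoted by $y[K]$. Edge sets may contain several copies of an edge. Their costs are counted with multiplicity, and ``$+$'' adds multiplicities. We write $T_F$ for the set of nodes of odd degree in $F$, and call $J$ a \emph{$T$-join} if $T_J=T$.

\begin{lemma}[Edmonds and Johnson~\cite{EJ}]\label{lem:join}
Let $T\subseteq V$ have even size, and let $c\ge0$. A minimum-cost $T$-join can be found in polynomial time. Its cost is at most $c(y)$ for every $y\ge 0$ that satisfies $y(\delta(U))\ge1$ whenever $|U\cap T|$ is odd.
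\end{lemma}

In a multigraph, let $\lambda(u,v)$ be the minimum size of a cut separating $u$ and $v$. To \emph{split off} two edges $uz$ and $zv$ at $z$ is to replace them by the edge $uv$, which is dropped if $u=v$. This operation does not increase the size of any cut.

\begin{lemma}[Lov\'asz~\cite{Lov}, see also Mader~\cite{Mad}]\label{lem:split}
Let $z$ be a node of a loopless multigraph in which all degrees are even. The edges at $z$ can be partitioned into pairs so that splitting off all the pairs preserves $\lambda(u,v)$ for all distinct nodes $u,v\neq z$.
\end{lemma}

Let $x\ge0$ be a rational vector on $\binom V2$. A set $U\subseteq V$ and its cut $\delta(U)$ are \emph{narrow} if $x(\delta(U))<2$. In particular, $V$ is narrow. Call two nodes equivalent if no narrow set contains exactly one of them. The equivalence classes are the \emph{blocks} of $x$; Figure~\ref{fig:ex} gives an example. By definition,
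\begin{equation}\label{eq:block}
x(\delta(U))\ge2\quad\text{whenever $U$ splits a block.}
\end{equation}
In other words, every narrow set is a union of blocks. The narrow sets need not form a chain, as they do for the $s-t$ path TSP. The following order of the blocks serves instead.

\begin{figure}[t]
\centering
\begin{tikzpicture}[v/.style={circle,draw,thick,fill=white,inner sep=1.5pt,font=\small}]
\draw[gray!25,line width=26pt,line cap=round] (65:2.4)--(-5:2.4);
\draw[gray!25,line width=26pt,line cap=round] (-55:2.4)--(-125:2.4);
\draw[gray!25,line width=26pt,line cap=round] (185:2.4)--(115:2.4);
\node[v] (p1) at (90:1.1) {$p_1$};
\node[v] (p2) at (-30:1.1) {$p_2$};
\node[v] (p3) at (210:1.1) {$p_3$};
\node[v] (a1) at (65:2.4) {$a_1$};
\node[v] (b1) at (-5:2.4) {$b_1$};
\node[v] (a2) at (-55:2.4) {$a_2$};
\node[v] (b2) at (-125:2.4) {$b_2$};
\node[v] (a3) at (185:2.4) {$a_3$};
\node[v] (b3) at (115:2.4) {$b_3$};
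\draw[very thick] (a1)--(b1) (a2)--(b2) (a3)--(b3);
\draw[thick,dashed] (p1)--(a1) (b1)--(p2) (p2)--(a2) (b2)--(p3) (p3)--(a3) (b3)--(p1);
\draw[thick,dotted] (p1)--(p2) (p2)--(p3) (p3)--(p1);
\end{tikzpicture}
\caption{A feasible (not optimal) solution $x$ for the groups $K_j=\{a_j,b_j\}$ $(j=1,2,3)$ and $K_4=\{p_1,p_2,p_3\}$. Solid, dashed and dotted edges have values $5/4$, $3/4$ and $1/4$. The shaded sets are narrow, and the blocks are the four groups. For each $j$, the nodes $b_{j-1},p_j,a_j$ (with $b_0=b_3$) are at distance $0$ from each other. All other distances are $1$, so $c(x)=9/2$.}\label{fig:ex}
\end{figure}

\begin{lemma}\label{lem:order}
In polynomial time one can find the blocks, a numbering $K_1,\dots,K_m$ of them, and narrow sets $U_1,\dots,U_m$ such that
\[
K_i\subseteq U_i\subseteq K_1\cup\dots\cup K_i\qquad(i=1,\dots,m).
\]
\end{lemma}
\begin{proof}
Compute a Gomory--Hu tree~\cite{GH} for the capacities $x$. This is a tree on $V$ in which the removal of any edge $uv$ leaves the two shores of a minimum $u$--$v$ cut. Call $uv$ \emph{light} if this cut is narrow. The ends of a tree edge that is not light are equivalent, while nodes on different sides of a light edge are not. So the blocks are the components left by removing the light edges.

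Contract the blocks, root the resulting tree anywhere, and number the blocks so that each comes after all its descendants. Let $U_i$ be the union of $K_i$ and its descendants. Then $U_m=V$, and every other $U_i$ is a shore of the cut of a light edge.
\end{proof}

It is known that Gomory--Hu trees solve the separation problem for proper functions~\cite{GGW}. We need this fact in the following form.

\begin{corollary}\label{cor:feasible}
For a proper function $f$, the following are equivalent: {\rm(i)} $x$ is feasible for {\rm(\ref{eq:lp})}; {\rm(ii)} $f(U_i)=0$ for all $i$; {\rm(iii)} $f(W)=0$ for every union $W$ of blocks.
\end{corollary}
\begin{proof}
Feasibility means that $f$ vanishes on all narrow sets, so (iii) implies (i), and (i) implies (ii). Assume (ii). Since $f$ is proper, it suffices to show $f(K_i)=0$, which we do by induction on $i$. The set $V\setminus K_i$ is the disjoint union of $V\setminus U_i$ and some blocks $K_h$ with $h<i$. As $f$ vanishes on each of these sets, $f(K_i)=f(V\setminus K_i)=0$.
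\end{proof}

\section{The Forest-with-Detours (FWD) Algorithm}\label{sec:alg}

From now on, $x^*$ is a rational optimal solution of (\ref{eq:lp}), and $K_i$ and $U_i$ are the sets given by Lemma~\ref{lem:order} for $x^*$. By Corollary~\ref{cor:feasible}, it is enough to find a multigraph with even degrees in which each block lies within one component.

A first attempt is to take a minimum-cost spanning tree of every block. This forest has no edge in any narrow cut, so its parity correction is cheap. But the forest itself may cost more than the LP solution it comes from: in Figure~\ref{fig:ex} it costs $5>9/2$. The reason is that $x$ uses each edge $a_jb_j$ for two blocks at once, and the forest pays for these blocks separately.

We therefore let each block use the earlier blocks free of charge. For $i=1,\dots,m$, call an edge \emph{free at stage $i$} if both of its ends lie in the same block $K_h$ for some $h<i$. Give the free edges length $0$ and all other edges $e$ length $c(e)$, and let $d_i$ be the resulting shortest-path distance on $V$. Each $d_i$ satisfies the triangle inequality. Moreover $d_1=c$, and for $i<m$,
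\begin{equation}\label{eq:d}
d_{i+1}\le d_i,\qquad d_{i+1}(a,b)=0\ \text{ for all }a,b\in K_i .
\end{equation}

Let $S_i$ be a spanning tree of $K_i$ of minimum $d_i$-length. For each edge $uv\in S_i$, take a shortest $u$--$v$ path for the lengths of stage $i$, and \emph{delete} its free edges. We call the remaining edge set $D_{uv}$ the \emph{detour} of $uv$. It may consist of the edge $uv$ alone. In any case,
\begin{equation}\label{eq:detour}
c(D_{uv})=d_i(u,v).
\end{equation}

In Figure~\ref{fig:ex} we get $d_1(S_1)=d_2(S_2)=1$ and $d_3(S_3)=d_4(S_4)=0$. For an edge $p_1p_2$ of $S_4$ we may take the path $p_1,a_1,b_1,p_2$, whose middle edge is deleted. This changes the degree parities of $a_1$ and $b_1$, and we leave it to the parity correction to repair them. The whole procedure is as follows.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1: Forest With Detours (FWD)}
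\begin{enumerate}\setlength{\itemsep}{1pt}
\item Find an optimal solution $x^*$ of (\ref{eq:lp}), and number its blocks $K_1,\dots,K_m$ as in Lemma~\ref{lem:order}.
\item For $i=1,\dots,m$, compute $d_i$, a spanning tree $S_i$ of $K_i$ of minimum $d_i$-length, and the detours $D_{uv}$ for $uv\in S_i$.
\item Put $F:=\sum_{i=1}^m\sum_{uv\in S_i}D_{uv}$.
\item Compute a $T_F$-join $J$ of minimum cost with respect to $c$.
\item In each component of $(V,F+J)$, shortcut an Euler tour to a cycle through all nodes of the component. Return these cycles.
\end{enumerate}
\end{minipage}}
\end{center}

The running time is polynomial. Given a rational $x\ge0$, Lemma~\ref{lem:order} and Corollary~\ref{cor:feasible} either show that $x$ is feasible or produce a narrow set $U_i$ with $f(U_i)=1$, which is a violated constraint. Hence the ellipsoid method~\cite{GLS} solves (\ref{eq:lp}) in polynomial time. Step~2 consists of at most $n$ computations of all shortest paths and of a minimum spanning tree, and Step~4 is covered by Lemma~\ref{lem:join}.

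\section{Analysis}\label{sec:analysis}

We show that $F$ has the two properties of the spanning tree in Wolsey's analysis. In Section~\ref{sec:parity} we check that $x^*/2$ bounds its parity correction. In Section~\ref{sec:reconnection} we prove that it connects every block and costs at most $c(x^*)$. Section~\ref{sec:ratio} combines these facts and draws the consequences.

\subsection{The parity correction vector}\label{sec:parity}

Although $F$ may have many edges in a narrow cut, their number is always even. For this reason nothing has to be added to $x^*/2$.

\begin{lemma}\label{lem:parity}
Every block contains an even number of nodes of $T_F$, and $c(J)\le\frac12c(x^*)$.
\end{lemma}
\begin{proof}
Let $uv\in S_i$. The odd-degree nodes of a $u$--$v$ path are $u$ and $v$, and both lie in $K_i$. Deleting a free edge changes the degree parity of two nodes of one block. So $T_{D_{uv}}$ meets every block in an even number of nodes. The same holds for $T_F$, which is the symmetric difference of all the sets $T_{D_{uv}}$.

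If $|U\cap T_F|$ is odd, then $U$ must therefore split a block, and $x^*(\delta(U))\ge2$ by (\ref{eq:block}). Thus Lemma~\ref{lem:join} applies with $y=x^*/2$.
\end{proof}

\subsection{Reconnection}\label{sec:reconnection}

We first verify that the detours can stand in for the tree edges.

\begin{lemma}\label{lem:connected}
Every block is contained in one component of $(V,F)$.
\end{lemma}
\begin{proof}
Suppose that this is true for all $K_h$ with $h<i$, and let $uv\in S_i$. Each edge of the path chosen for $uv$ either belongs to $F$ or has both ends in one block $K_h$ with $h<i$. In both cases its ends are connected in $F$. Hence so are $u$ and $v$. Since $S_i$ spans $K_i$, the statement follows for $K_i$.
\end{proof}

The main step is the bound on the cost. Here we use that every block is separated from all later blocks by a single narrow cut.

\begin{lemma}\label{lem:cost}
\[
\sum_{i=1}^m d_i(S_i)\le c(x^*).
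\]
\end{lemma}
\begin{proof}
We remove the blocks one at a time, and keep a fractional solution on the nodes that remain. Let $V_i:=K_i\cup\dots\cup K_m$. For $W\subseteq V_i$, let $\delta_i(W)$ be the set of edges between $W$ and $V_i\setminus W$. Call a rational vector $y\ge0$ on $\binom{V_i}2$ \emph{$i$-admissible} if for every $j\ge i$,
\begin{itemize}
\item[(a)] $y(\delta_i(W))\ge2$ for every $W\subseteq V_i$ that splits $K_j$, and
\item[(b)] $y(\delta_i(U_j\cap V_i))<2$.
\end{itemize}
By (\ref{eq:block}) and Lemma~\ref{lem:order}, $x^*$ is $1$-admissible.

The first claim says that we can delete the cut around $K_i$ and still pay for $S_i$. It rests on a degree count like the one with which Seb\H{o} and van Zuylen~\cite{SvZ} verify Hall's condition for their reconnection.

\begin{claim}\label{cl:tree}
If $y$ is $i$-admissible, then $d_i(S_i)\le d_i(y[K_i])$.
\end{claim}
\begin{claimproof}
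By Lemma~\ref{lem:order} we have $U_i\cap V_i=K_i$, so (b) gives $y(\delta_i(K_i))<2$. Let $W_1,\dots,W_p$ be a partition of $K_i$ into $p\ge2$ nonempty sets. Each of them splits $K_i$. By (a), the total $y$-value of the edges joining two different parts is
\begin{equation}\label{eq:partition}
\frac12\Bigl(\sum_{t=1}^p y(\delta_i(W_t))-y(\delta_i(K_i))\Bigr)\ \ge\ \frac12(2p-2)=p-1 .
\end{equation}

For $\theta\ge0$, let $p(\theta)$ be the number of components of the graph on $K_i$ formed by the edges of $d_i$-length at most $\theta$. As a minimum spanning tree, $S_i$ has exactly $p(\theta)-1$ edges longer than $\theta$. Let $E_\theta$ be the set of all edges inside $K_i$ that are longer than $\theta$. It contains every edge between two of the components. So $y(E_\theta)\ge p(\theta)-1$, by (\ref{eq:partition}) if $p(\theta)\ge2$ and trivially otherwise. Therefore
\[
d_i(S_i)=\int_0^\infty\bigl(p(\theta)-1\bigr)\,\mathrm{d}\theta\ \le\ \int_0^\infty y(E_\theta)\,\mathrm{d}\theta=d_i(y[K_i]),
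\]
as claimed.
\end{claimproof}

The value of $y$ on the deleted cut has not been spent. The second claim hands it on to the later blocks, in the form of detours through $K_i$.

\begin{claim}\label{cl:split}
If $i<m$ and $y$ is $i$-admissible, then there is an $(i+1)$-admissible vector $y'$ with
\[
d_{i+1}(y')\le d_i(y)-d_i(y[K_i]).
\]
\end{claim}
\begin{claimproof}
Choose a positive integer $N$ such that all entries of $Ny$ are even integers. Let $G$ be the multigraph on $V_i$ with $Ny(e)$ copies of each edge $e$. Delete the edges inside $K_i$ and contract $K_i$ to a node $z$. In the resulting multigraph $G'$ all degrees are even. Split off all edges at $z$ according to Lemma~\ref{lem:split}, and remove $z$. This gives a multigraph $G''$ on $V_{i+1}$. Let $y'$ be its vector of edge multiplicities, divided by $N$.

To check (a), let $u$ and $v$ be distinct nodes of $K_j$, where $j>i$. In $G$ we have $\lambda(u,v)\ge2N$. The same holds in $G'$, because each cut of $G'$ is a cut of $G$, and it holds in $G''$ by Lemma~\ref{lem:split}. So $y'(\delta_{i+1}(W))\ge2$ for every $W\subseteq V_{i+1}$ that splits $K_j$.

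To check (b), let $j>i$. The set $U_j$ is a union of blocks, so it either contains $K_i$ or is disjoint from it. The cut of $G$ defined by $U_j\cap V_i$ is therefore also a cut of $G'$, of the same size. Splitting off does not enlarge this cut, and it leaves $z$ isolated. Hence
\[
y'(\delta_{i+1}(U_j\cap V_{i+1}))\le y(\delta_i(U_j\cap V_i))<2 .
\]

It remains to compare the lengths. An edge $e$ of $G$ with no end in $K_i$ is kept in $G''$, and $d_{i+1}(e)\le d_i(e)$. Every other edge $uv$ of $G''$ replaces two edges $ua$ and $bv$ of $G$ with $a,b\in K_i$. By (\ref{eq:d}),
\[
d_{i+1}(u,v)\le d_{i+1}(u,a)+d_{i+1}(a,b)+d_{i+1}(b,v)\le d_i(u,a)+d_i(b,v).
\]
Each edge of $G$ is charged at most once in this way, and the edges inside $K_i$ are not charged at all. Summing over the edges of $G''$ and dividing by $N$ proves the inequality.
\end{claimproof}

Starting from $y_1:=x^*$, Claim~\ref{cl:split} yields an $i$-admissible vector $y_i$ for every $i\le m$. The two claims together give
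\[
d_i(S_i)\le d_i(y_i)-d_{i+1}(y_{i+1})\quad\text{for } i<m,\qquad d_m(S_m)\le d_m(y_m).
\]
The right-hand sides add up to $d_1(y_1)=c(x^*)$.
\end{proof}

\subsection{Ratio}\label{sec:ratio}

We can now collect the bounds of the two previous subsections.

\begin{theorem}\label{thm:main}
For every metric $c$ and every proper function $f$, the FWD algorithm finds in polynomial time an $f$-multicycle of cost at most $\frac32\lin$. In particular, it is a $3/2$-approximation algorithm for the metric Steiner multicycle problem, and the integrality gap of the cut LP is at most $3/2$.
\end{theorem}
\begin{proof}
We go through the parts of the solution.

\smallskip\noindent\textbf{Forest and reconnection:}
By (\ref{eq:detour}) and Lemma~\ref{lem:cost},
\begin{equation}\label{eq:F}
c(F)=\sum_{i=1}^m d_i(S_i)\le\lin .
\end{equation}

\noindent\textbf{Parity correction:}
By Lemma~\ref{lem:parity},
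\begin{equation}\label{eq:J}
c(J)\le\tfrac12\lin .
\end{equation}

\noindent\textbf{Total:}
All degrees in $F+J$ are even, so Step~5 can be carried out. By Lemma~\ref{lem:connected}, the node set $W$ of each component is a union of blocks, and so $f(W)=0$ by Corollary~\ref{cor:feasible}. The output is therefore an $f$-multicycle. By the triangle inequality it costs at most $c(F)+c(J)\le\frac32\lin$. The running time was bounded in Section~\ref{sec:alg}.
\end{proof}

The first consequence concerns \emph{survivable network design} with a uniform requirement $k$ and multiple copies. The input is a connected graph with nonnegative edge costs and a list of node pairs. We must buy copies of edges, paying for each copy, so that every listed pair is joined by $k$ edge-disjoint paths. The natural LP asks for $x\ge0$ with $x(\delta(U))\ge k$ whenever $U$ separates a listed pair.

For $k=1$ this is the Steiner forest problem, and the LP has integrality gap $2$. For $k\ge2$ and arbitrary pairs we know of no earlier ratio better than Jain's~$2$~\cite{Jain}. When the list consists of all pairs of one terminal set, the ratios below are classical~\cite{FJ,GB}, and better ones are known for spanning subgraphs with large $k$~\cite{HKZ}.

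\begin{corollary}\label{cor:sndp}
For survivable network design with uniform requirement $k\ge2$ and multiple copies, a solution within a factor $\rho_k$ of the LP optimum can be found in polynomial time, where $\rho_k=\frac32$ for even $k$ and $\rho_k=\frac32+\frac1{2k}$ for odd $k$.
\end{corollary}
\begin{proof}
Let $L$ be the LP optimum and let $c$ be the shortest-path metric of the graph. Put $f(U)=1$ if $U$ separates a listed pair, and $f(U)=0$ otherwise. This function is proper. Scaling an optimal LP solution by $2/k$ shows that $\lin\le 2L/k$.

Let $f(U)=1$. By Corollary~\ref{cor:feasible}, $U$ splits a block, so $F$ has an edge in $\delta(U)$ by Lemma~\ref{lem:connected}. Since all degrees in $F+J$ are even, $F+J$ has at least two edges in $\delta(U)$. Hence $\lceil k/2\rceil$ copies of $F$ and $\lfloor k/2\rfloor$ copies of $J$ together have at least $k$ edges in $\delta(U)$. Replacing each edge by a shortest path of the graph keeps the cost and decreases no cut. The result is feasible by Menger's theorem. By (\ref{eq:F}) and (\ref{eq:J}), it costs at most $\bigl(\lceil k/2\rceil+\frac12\lfloor k/2\rfloor\bigr)\cdot 2L/k=\rho_kL$.
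\end{proof}

The second consequence concerns the \emph{exact cycle, path and tree partitioning} problems. Given a metric and a divisor $k\ge3$ of $n$, they ask for a cheapest cover of $V$ by node-disjoint cycles, paths or trees with exactly $k$ nodes each. Goemans and Williamson~\cite{GW} obtained the ratio $4(1-\frac1k)(1-\frac1n)$ for all three, and we are not aware of an improvement for general $k$. We keep their reduction and replace their doubled forest by our multicycle.

\begin{corollary}\label{cor:partition}
The metric exact cycle, path and tree partitioning problems have polynomial-time $3(1-\frac1k)$-approximation algorithms.
\end{corollary}
\begin{proof}
Put $f(U)=0$ if $k$ divides $|U|$, and $f(U)=1$ otherwise. This function is proper. Theorem~\ref{thm:main} gives a multicycle of cost at most $\frac32\lin$ in which the number of nodes of every cycle is a multiple of $k$. Number the edges along each cycle, and remove from it the most expensive residue class modulo $k$. What remains is a partition into paths of $k$ nodes, of cost at most $\frac32(1-\frac1k)\lin$.

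Doubling a partition into paths or trees of $k$ nodes gives a feasible solution of (\ref{eq:lp}). So $\lin$ is at most twice the optimum of either problem, which proves these two cases. A partition into cycles of $k$ nodes is itself feasible for (\ref{eq:lp}), and closing each of our paths to a cycle at most doubles its cost. This proves the remaining case.
\end{proof}

The analysis in Theorem~\ref{thm:main} is tight. If $V$ is the only group, then $V$ is the only block and FWD is Christofides' algorithm, whose ratio comes arbitrarily close to $3/2$~\cite{CN}. The same special case shows that any smaller ratio for Steiner multicycles would hold for the metric TSP as well.

\bigskip\noindent{\bf Conclusion: }
Christofides' ratio and Wolsey's bound extend from one group to arbitrarily many. The integrality gap of the cut LP now lies between $4/3$, the well-known lower bound for the TSP, and $3/2$. We have not transferred the small gain of \cite{KKO1,KKO2,GKL}. Our parity correction serves all blocks at once, so a TSP algorithm cannot simply be run on each block. It remains open whether the two problems have the same integrality gap, and whether a bound below $2$ holds in Corollary~\ref{cor:sndp} when different pairs have different even requirements.

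\end{document}
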